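\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cl}{\mathrm{cl}}

\title{A Dichotomy for the Capacity of Acyclic Noisy Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

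\begin{document}
\maketitle

\begin{abstract}
\emph{Unified coding theorems} give achievable rates for every acyclic network of noisy channels, but the capacity is known only in special cases. We determine exactly which network topologies have a computable capacity. Our networks have one source, one destination, and independent memoryless channels with arbitrary sets of transmitters and receivers. A topology is \emph{nested} if every channel has one receiver and, of any two transmitters of a channel, the earlier one lies on every path from the source to the later one. We prove the following.
\begin{enumerate}
\item On a nested topology, the capacity equals the cut-set bound for every choice of channels.
\item On \emph{every} other topology, no algorithm can approximate the capacity to within any fixed number of bits. Hence no computable inner or outer bound is tight, even up to a constant gap.
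\item The second statement reduces to two minimal networks, whose capacities we show to be uncomputable. One is the primitive relay channel whose relay observes only the channel state. The other is the diamond network in which two relays, fed by noiseless links, share a multiple access channel.
\end{enumerate}
\end{abstract}

\section{Introduction}

\subsection{Background of Capacity Problems for Acyclic Networks}

A source sends a message to a destination through relays and noisy channels. If all channels are point-to-point, the capacity is the value of a minimum cut~\cite{SYC,KEM}. Once a channel has more terminals, we usually have only bounds.

The achievability theory is very general. Lee and Chung~\cite{LC} gave one random coding bound for all acyclic memoryless networks, and Li~\cite{LiAuto} automated the search for such bounds. Liu and Li~\cite{LL} gave a one-shot counterpart, which is developed in Liu's thesis~\cite{Liu}. That thesis proposes automated one-shot inner bounds and new outer bounds as future work.

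Behind this program is a basic question: \emph{for which networks can inner and outer bounds be made to meet?} The usual goal is a single-letter formula, and the least we expect of such a formula is that it lets us compute the capacity~\cite{Korner}.

\subsection{Our Contributions}

We answer this question for every acyclic topology of independent channels with one source and one destination (Theorem~\ref{thm:main}). Either max-flow min-cut holds for all channels on the topology, or the capacity cannot be computed, even approximately. No topology lies in between, and a simple graph condition tells the two cases apart.

The main work is to treat the two minimal non-nested networks (Theorems~\ref{thm:relay} and~\ref{thm:diamond}). They are very restricted: each has a single channel with three terminals, and all other links are noiseless. We start from an undecidable problem about finite permutations, due to Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV,BCV}. We then design channels in which a good code must pair up channel uses so that two uses share one check symbol. The pairings play the role of the permutations.

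The difficulty is the converse, since a code need not have any visible structure. We prove a \emph{lookup lemma}, which extracts permutations from an approximately submodular set function, and apply it to both networks.

\subsection{Related Work}

\paragraph{Primitive relay channels.} The model with rate-limited state information at the decoder was introduced by Ahlswede and Han~\cite{AH}, and the primitive relay channel was studied in~\cite{Cover,Kim}. The capacity is known in special cases~\cite{Kim,ARY}, and converses beyond the cut-set bound appear in~\cite{TU,WBO,EGN}. A recently proposed formula for the general relay channel~\cite{Pon} was refuted in~\cite{Shiu}.

\paragraph{Networks with multiple access.} Inner and outer bounds for the multiple access diamond were given in~\cite{TK,KLC,SK}. The nested case of our theorem uses only classical tools, namely flows and superposition coding~\cite{SW}. It extends the relay channel with orthogonal sender components solved in~\cite{EZ}.

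\paragraph{Undecidability.} Exact solvability of network coding is undecidable~\cite{LiUnd}, as are related problems on entropic matroids~\cite{KY}. Those results use networks with many messages and unboundedly many nodes. Approximating capacity is undecidable for channels with memory~\cite{EP}. In our setting the topology is fixed, there is one message, and the channels are memoryless.

\paragraph{Techniques.} Besides~\cite{BCLV,BCV}, we use linearity testing~\cite{BLR,BCHKS}. Its use for rounding approximate Boolean homomorphisms is in the spirit of~\cite{Farah}. The lists in Appendix~\ref{app:lookup} adapt the density-restoring argument of~\cite{GLMWZ}.

\section{Network Model}

Logarithms are to base $2$, and $[n]:=\{1,\ldots,n\}$. For a set function $h$ we write $h(D|D'):=h(D\cup D')-h(D')$. For functions of subspaces, the union is replaced by the sum.

\begin{definition}[Topology]
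A \emph{topology} has nodes $[N]$, $N\ge2$, and finitely many \emph{components}. A component $e$ has nonempty sets $\mathcal I_e$ of transmitters and $\mathcal O_e$ of receivers, with $\max\mathcal I_e<\min\mathcal O_e$. It gives an arc from each of its transmitters to each of its receivers. Node $1$ is the source and node $N$ is the destination. We require that every node lies on a directed path from $1$ to $N$.
\end{definition}

A \emph{network} on a topology assigns to each component $e$ a memoryless channel $P_{Y_e|X_e}$. This channel has one finite input alphabet per transmitter and one finite output alphabet per receiver. Different components have independent noise. In algorithmic statements, transition probabilities are rational.

Codes are those of the $n$-fold acyclic network in~\cite{LC,Liu}. Node $1$ holds a uniform message. In increasing order, each node maps the length-$n$ sequences it has received to the length-$n$ sequences it sends. Node $N$ then estimates the message. The \emph{capacity} $C$ is the supremum of the rates achievable with vanishing average error probability. As usual, deterministic codes suffice. The \emph{cut-set bound} is
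\[
C_{\rm cut}:=\max_{(P_{X_e})_e}\ \min_{\Theta:\,1\in\Theta,\,N\notin\Theta}\ \sum_e I(X_{e,\Theta};Y_{e,\Theta^c}\,|\,X_{e,\Theta^c}),
\]
where $X_{e,\Theta}$ and $Y_{e,\Theta}$ collect the inputs and outputs of $e$ at nodes in $\Theta$. It can be computed to any precision.

\begin{definition}[Nested topology]
A topology is \emph{nested} if every component has exactly one receiver and, whenever $a<a'$ are transmitters of the same component, every path from $1$ to $a'$ contains $a$.
\end{definition}

\section{Main Theorem for Acyclic Networks}

Call a class of networks \emph{hard} if there is an algorithm with the following behavior. Given a Turing machine and a positive integer $\Gamma$, it outputs a network in the class and an integer $\sR$ such that
\[
C\ge\sR\ \text{ if the machine halts},\qquad C\le\sR-\Gamma\ \text{ if it does not}.
\]

\begin{theorem}[Dichotomy]\label{thm:main}
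Fix a topology.
\begin{enumerate}
\item[(a)] If it is nested, then $C=C_{\rm cut}$ for every network on it.
\item[(b)] If it is not nested, then the class of networks on it is hard.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:bounds}
Fix a non-nested topology and a positive integer $\Gamma$.
\begin{enumerate}
\item[(i)] Every lower bound on $C$ that can be computed to any precision is less than $C-\Gamma$ for some network.
\item[(ii)] If an algorithm lists, for each network, a sequence of rational upper bounds on $C$, then for some network all of them are at least $C+\Gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}
If (i) failed, the reduction with gap $\Gamma+1$ would decide the halting problem. If (ii) failed, a machine would run forever exactly when some listed bound is below $\sR$. The non-halting machines would then be enumerable.
\end{proof}

Part (i) covers every inner bound given by a max--min of mutual informations, over a computable number of letters and auxiliary variables of computably bounded size. Part (ii) covers every automated search for converses.

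Theorem~\ref{thm:main}(b) rests on the next two theorems. A \emph{link of rate $R$}, for an integer $R$, is a noiseless channel with $2^R$ symbols.

\begin{theorem}[Primitive relay channel]\label{thm:relay}
Consider networks in which the destination observes a function $Y$ of the source's input $X$ and an i.i.d.\ uniform state $U$, while a relay observes only $U$ and has a link to the destination. This class is hard.
\end{theorem}

\begin{theorem}[Multiple access diamond]\label{thm:diamond}
Consider networks in which the source has a link to each of two relays, and the relays are the transmitters of a deterministic multiple access channel to the destination. This class is hard.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{(a), converse.} Order the components by their largest transmitter. The inputs of a component at any node other than $1$ are then functions of that node's outputs from earlier components. For every cut $\Theta$, Fano's inequality and the chain rule in this order give
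\[
nR-o(n)\le\sum_e I(X^n_{e,\Theta};Y^n_{e,\Theta^c}|X^n_{e,\Theta^c}).
\]
By memorylessness and concavity, each term is at most $n$ times its single-letter version at the time-averaged input distribution. Hence $C\le C_{\rm cut}$.

\emph{(a), achievability.} Fix distributions attaining $C_{\rm cut}$. For a component $e$ with transmitters $a_1<\cdots<a_k$ and receiver $b$, put
\[
c_{e,j}:=I(X_{a_1},\ldots,X_{a_j};Y_e\,|\,X_{a_{j+1}},\ldots,X_{a_k}).
\]
Replace $e$ by a path $e_1\to\cdots\to e_k\to b$ whose $j$-th arc has capacity $c_{e,j}$, together with arcs $a_j\to e_j$ of infinite capacity.

Consider a finite cut of this flow network, and let $\Theta$ be the set of original nodes on its source side. Suppose that $b\notin\Theta$ and that $\Theta$ contains a transmitter of $e$. Then the cut contains the $j$-th arc of the path for some $j$ with $\Theta\cap\mathcal I_e\subseteq\{a_1,\ldots,a_j\}$. For such $j$ we have $c_{e,j}\ge I(X_{e,\Theta};Y_e|X_{e,\Theta^c})$. So there is a flow of value at least $C_{\rm cut}$.

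Scale the flow down slightly, decompose it into paths, and assign a sub-message to each path. Every node will decode the sub-messages whose paths contain it. Let $f_j$ be the rate entering $e$ at $a_j$. By nestedness, $a_j$ knows the sub-messages entering at $a_j,\ldots,a_k$. Superposition coding, with $a_k$ as the base layer, lets $b$ decode them all if $f_1+\cdots+f_j<c_{e,j}$ for every $j$ with $f_j>0$~\cite{SW,EK}. These inequalities follow from the flow constraints.

\emph{(b).} Suppose that some component has receivers $b<c$, and let $a$ be one of its transmitters. Choose paths from $b$ and from $c$ to $N$, and let $x$ be their first common node. Then $x\ne b$. Let the component carry the channel of Theorem~\ref{thm:relay}, with input at $a$, output $U$ at $b$, and output $Y$ at $c$. Put links of the relay's rate on the path from $b$ to $x$. Put links large enough to forward everything on paths from $1$ to $a$, from $c$ to $x$, and from $x$ to $N$.

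Otherwise, some component with receiver $c$ has transmitters $a<a'$, and there is a path from $1$ to $a'$ that avoids $a$. Let $x$ be the last node this path shares with a chosen path from $1$ to $a$. Then $x\notin\{a,a'\}$. Let the component carry the multiple access channel of Theorem~\ref{thm:diamond}, with inputs at $a$ and $a'$. Put links of the two given rates on the paths from $x$ to $a$ and from $x$ to $a'$. Put large links on paths from $1$ to $x$ and from $c$ to $N$.

In both cases, links that belong to one component run in parallel, and all unused alphabets are trivial. Codes for the resulting network and for the minimal network simulate each other, so the two capacities are equal.
\end{proof}

\section{Wiring Puzzles and the Lookup Lemma}

\subsection{Wiring Puzzles}

\begin{definition}[Puzzle]
A \emph{puzzle} has \emph{types} $[m]$, a set $\mathrm{ch}(k)\subseteq[k-1]$ of children for each type $k$, and a nonempty family of \emph{clauses}. Write $l\preceq k$ if $l=k$ or $l$ is a descendant of $k$. We require that each $l\preceq k$ is reached from $k$ by exactly one chain of children.

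A clause is a set of \emph{atoms}. An atom is a tuple $(k,\alpha,k',\alpha')$ with $k\ne k'$ and $\alpha,\alpha'\in\{0,1\}$, such that exactly one type $l$ satisfies both $l\preceq k$ and $l\preceq k'$. We call $l$ its \emph{common type}.
\end{definition}

A \emph{wiring} of size $n$ consists of permutations $\sigma_1,\ldots,\sigma_m$ of $\Omega:=[n]\times\{0,1\}$. For the chain $k=k_0,\ldots,k_s=l$, put $\phi_{k,l}:=\sigma_{k_s}\circ\cdots\circ\sigma_{k_0}$. An atom with common type $l$ \emph{holds at} $i\in[n]$ if $\phi_{k,l}(i,\alpha)=\phi_{k',l}(i,\alpha')$. The index $i$ is \emph{satisfied} if all atoms of some clause hold at $i$.

\begin{proposition}\label{prop:puzzle}
From a Turing machine one can compute a puzzle and a rational $\lambda>0$ with the following properties. If the machine halts, some wiring satisfies all its indices. Otherwise, every wiring of every size $n$ leaves at least $\lambda n$ indices unsatisfied.
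\end{proposition}

This is derived from~\cite{BCLV,BCV} in Appendix~\ref{app:puzzle}.

\subsection{Addresses}

Put $\gamma_k:=2^k$ and $\delta_k:=\sum_{l\preceq k}\gamma_l$, so that $\gamma_{k'}\ge\delta_k+1$ whenever $k'>k$. Fix a positive integer $\ell$. A \emph{record} of type $k$ has one field of $\gamma_l\ell$ bits for each $l\preceq k$. Let $\Sigma_k$ be the set of these records. A \emph{slot} is a pair $(k,\alpha)\in[m]\times\{0,1\}$, and $M:=2m$ is the number of slots.

An \emph{address symbol} gives, for each slot, a \emph{label} $z_k(\alpha)\in\{0,1\}^{\gamma_k\ell}$ and a record $r^-_k(\alpha)\in\Sigma_k$. It must obey at least one clause, in the following sense: for every atom $(k,\alpha,k',\alpha')$ of the clause, $r_k^-(\alpha)$ and $r^-_{k'}(\alpha')$ agree in the field of the common type. Let $\cT$ be the set of address symbols, and let $\Lambda_0$ be the number of label bits in one symbol. Each symbol also defines the records
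\[
r_k^+(\alpha):=\big(z_k(\alpha),\,(r_l^-(\alpha))_{l\in\mathrm{ch}(k)}\big)\in\Sigma_k .
\]

A word $t\in\cT^n$ has a label and two records $r^\pm(j)$ at each of the $Mn$ \emph{ports} $j=(k,p)\in[m]\times\Omega$. Let $z(t)\in\{0,1\}^{n\Lambda_0}$ be its label string. For a wiring, write $\sigma(k,p):=(k,\sigma_k(p))$.

\begin{lemma}\label{lem:complete}
If a wiring satisfies all its indices, then every label string equals $z(t)$ for a unique $t\in\cT^n$ with $r^-(j)=r^+(\sigma j)$ for all ports $j$.
\end{lemma}

\begin{proof}
The equations define the records by induction on the type. Field $l$ of $r^-(k,p)$ is then the label at port $(l,\phi_{k,l}(p))$. So each symbol obeys a clause whose atoms hold at its index.
\end{proof}

\subsection{Lookup Lemma}

A \emph{cell} is a triple $(\pm,j,r)$, where $j$ is a port of type $k$ and $r\in\Sigma_k$. Let $\cC^+$ and $\cC^-$ be the sets of cells of each sign. A word $t$ \emph{selects} the cells $t^\pm:=\{(\pm,j,r^\pm(j))\}_j$.

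\begin{definition}
A \emph{$\xi$-rank} is a monotone function $h$ on the subsets of $\cC^+\cup\cC^-$ with $h(\emptyset)=0$ and $h(\cC^+)\ge|\cC^+|-2Mn$, such that for all $D,D',D''$,
\begin{equation}\label{eq:rank}
h(D|D'\cup D'')\le h(D|D')+\xi n,\qquad h(D|D')\le|D|+\xi n .
\end{equation}
\end{definition}

Informally, $h$ measures the information stored in a set of cells, and the $+$ cells are nearly independent. The next lemma says that if the selected $-$ cells determine the selected $+$ cells for many words, then the puzzle is nearly solvable.

\begin{lemma}[Lookup Lemma]\label{lem:lookup}
From a puzzle and a rational $\lambda>0$, one can compute a rational $\xi\in(0,1)$ and an integer $\ell_0$ with the following property. Suppose that every wiring leaves at least a fraction $\lambda$ of its indices unsatisfied. Then, for all $\ell\ge\ell_0$, all $n$, and every $\xi$-rank $h$,
\[
\big|\{z(t):\ t\in\cT^n,\ h(t^+|t^-)\le\xi n\}\big|\le2^{n(\Lambda_0-\xi\ell/2)}.
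\]
\end{lemma}

The proof is in Appendix~\ref{app:lookup}. We use the lemma together with a form of Fano's inequality. If $X$ takes at most $2^x$ values, and $\mathcal F$ is a set of at most $2^{x-y}$ values determined by $W$, then
\begin{equation}\label{eq:fano}
y\,\Pb(X\in\mathcal F)\le x-H(X|W)+1 .
\end{equation}
Now let $T$ be a random word and let $h$ be determined by $W$. Suppose that, with probability at least $1/2$, $h$ is a $\xi$-rank and $h(T^+|T^-)\le\xi n$. Under the hypotheses of Lemma~\ref{lem:lookup}, we get
\begin{equation}\label{eq:loss}
H(z(T)|W)\le1+n(\Lambda_0-\xi\ell/4).
\end{equation}

\section{Stores and Queries}

Both minimal networks are built from the same linear objects. Given a machine and $\Gamma$, compute the puzzle, $\lambda$, $\xi$ and $\ell_0$. Put
\begin{equation}\label{eq:par}
\Delta:=\Gamma+3,\qquad\kappa:=\lceil16\Delta/\xi\rceil,\qquad\text{and choose }\ell\ge\ell_0\text{ with }\ \xi\ell/4>M\kappa+\Delta+1 .
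\end{equation}
Let $\F$ be the field with $2^\kappa$ elements. The last parameter is a large integer $\mu$, and we set $d:=\mu^2$.

From now on, $O(\cdot)$ and $o(\cdot)$ refer to $\mu\to\infty$ with the other parameters fixed. All such bounds are uniform in $n$ and in the code, and they are effective. A sufficiently large $\mu$ can therefore be computed.

A \emph{store} of type $k$ is a pair of tables $u=(a,b)$, with $a\in\F^{4^\mu}$ and $b\in(\F^d)^{\Sigma_k}$. A \emph{query} is a triple $q=(g,r,v)\in[4^\mu]\times\Sigma_k\times\F^d$ with $v_1=1$. Its vector $\vec q$ is the store that has $1$ in entry $g$ of $a$, has $v$ in block $r$ of $b$, and is zero elsewhere. Thus $\langle\vec q,u\rangle=a_g+\langle v,b_r\rangle$.

In one channel use, each slot has two stores $u^\pm=(a^\pm,b^\pm)$ and two queries $q^\pm=(g^\pm,r^\pm,v^\pm)$. The records $r^\pm$ of all slots come from a single symbol of $\cT$. Some parts are \emph{open}, and the rest are \emph{closed}.
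\begin{itemize}
\item The open parts of the stores are the tables $a^-$ and $b^+$. Let $\Lambda_1$ be their total number of bits per use. This is half the size of all the stores.
\item The open parts of the queries are the labels and all $g^-$ and $v^+$. They have $\Lambda_2:=\Lambda_0+M(2\mu+(d-1)\kappa)$ bits per use.
\end{itemize}
Suppose a wiring satisfies all its indices. By Lemma~\ref{lem:complete}, any values of the open parts extend uniquely to \emph{matched} queries, meaning $q^-(j)=q^+(\sigma j)$ for all $j$. The same holds for stores.

For a block of $n$ uses, capital letters denote random variables. The stores are $U=(A^\pm,B^\pm)$, and the queries are $Q=(T,G^\pm,V^\pm)$. Subscripts $\op$ and $\cl$ mark open and closed parts. We identify the cell $(\pm,j,r)$ with block $r$ of the table $b^\pm(j)$, and write $B_D$ for the contents of a set $D$ of cells. Finally, $A^\pm_G$ is the list of entries of the tables $A^\pm$ selected by $G^\pm$.

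\begin{lemma}\label{lem:spread}
Suppose that $H(Q_\op|W)\ge n(\Lambda_2-M\kappa-\Delta)$.
\begin{enumerate}
\item[(i)] Take $2^\mu$ copies of $G^-$, conditionally i.i.d.\ given some function of $(W,T)$. The expected total number of distinct table entries they select is at least $2^\mu Mn(1-o(1))$.
\item[(ii)] Take $d$ copies of $V^+$, conditionally i.i.d.\ given some function of $(W,T,G^+)$. At each port, consider the codimension in $\F^d$ of the span of the $d$ vectors. The sum of these codimensions has expectation $o(nd)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta_j$ be the amount by which the conditional entropy of the variable at port $j$ falls short of its maximum.

In (i) we have $\sum_j\Delta_j\le n(M\kappa+\Delta)+H(T)=O(n)$. By~\eqref{eq:fano}, a new copy repeats an earlier value at port $j$ with probability at most $(\Delta_j+1)/\mu$. Summing over ports and copies proves (i).

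In (ii) we also condition on $G^+$, so $\sum_j\Delta_j=O(n\mu)$. The span of $i$ vectors contains at most $|\F|^{i-1}$ of the $|\F|^{d-1}$ admissible vectors. By~\eqref{eq:fano}, the next vector lies in this span with probability at most $(\Delta_j+1)/((d-i)\kappa)$. The sum over $j$ and $i<d$ is $O(n\mu\log d)=o(nd)$.
\end{proof}

\section{Primitive Relay Channel}

In this section we prove Theorem~\ref{thm:relay}.

\subsection{Problem Formulation}

The \emph{pivot} of a $-$ store with query $(g,r,v)$ is the first entry of block $r$ of its $b$-table. The pivot of a $+$ store is entry $g$ of its $a$-table. In both cases, the pivot lies in the closed part and $\vec q$ equals $1$ there. Put
\[
\tilde u:=u-u_{\rm pivot}\,\vec q .
\]
The \emph{reading} is the closed part of $\tilde u$, with the pivot entry deleted. The \emph{mask} is the open part of $\tilde u$. For a fixed query, the map from $u$ to (reading, mask) is a linear surjection with kernel $\F\vec q$.

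The state consists of all the stores of a channel use and is uniform. The input consists of the queries and one data symbol in $\F$ for each mask entry. The output $Y$ consists of the open parts of the queries, the readings, and the sums of data and masks. The relay's link has rate $\Lambda_1$. Put
\[
\sR:=\Lambda_1+\Lambda_2-M\kappa .
\]

\subsection{Achievability}

Suppose the machine halts, and take a wiring of size $n$ that satisfies all its indices. The relay sends $u^-(j)-u^+(\sigma j)$ for every port $j$, which takes $n\Lambda_1$ bits. The source sends matched queries, with message bits in their open parts. At each $-$ store, it sets to zero the data symbol added to entry $g$ of the mask. All other data symbols carry message bits.

The destination sees the open parts, so it knows all the queries. Consider $u=u^-(j)$ and $u'=u^+(\sigma j)$, with common query $q$. We have $\tilde u-\tilde u'=u-u'-\theta\vec q$ for some $\theta\in\F$. Entry $g$ of the $a$-table is zero in $\tilde u'$, and is known in $\tilde u$ because its data symbol is zero. This gives $\theta$, and hence $\tilde u-\tilde u'$.

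The readings give the $b$-table of $\tilde u$ and the $a$-table of $\tilde u'$. So the destination knows both masks and recovers the data. The code sends $n\sR$ bits without error, and repeating it shows $C\ge\sR$.

\subsection{Converse}

Suppose that the machine does not halt and that $C>\sR-\Gamma$. By Fano's inequality, there are a blocklength $n$, an input $X$ independent of $U$, and a function $J$ of $U$, such that $H(J)\le n\Lambda_1$ and $I(X;Y,J)\ge n(\sR-\Delta)$.

For a subspace $\sV$ of the $n$-letter state space, define
\[
\omega(\sV):=H(J\,|\,U\bmod\sV)/\kappa .
\]
This function is monotone, and $\omega(\sV)\le\dim\sV$. It is also submodular, because $H(J,U\bmod\sV)$ is submodular in $\sV$ and $H(U\bmod\sV)$ is modular. Let $\sL^\pm$ be the span of the query vectors at the $\pm$ stores, and let $\sL:=\sL^-+\sL^+$.

\emph{Step 1: two rate bounds.} Apart from $Q_\op$, the output is uniform and independent of $X$. Given $X$, the output is equivalent to $U\bmod\sL$. Hence
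\[
I(X;Y,J)=I(X;Y)+H(J|Y)-H(J|X,Y)\le H(Q_\op)+n\Lambda_1-\kappa\,\E\,\omega(\sL).
\]
It follows that
\begin{equation}\label{eq:r1}
H(Q_\op)\ge n(\Lambda_2-M\kappa-\Delta),\qquad\E\,\omega(\sL)\le n(M+\Delta/\kappa).
\end{equation}
In particular, Lemma~\ref{lem:spread} applies with constant $W$.

Given $Q$ and $U_\cl$, the readings are fixed and the masks are uniform. So $I(X;Y|Q,U_\cl)=0$, and
\[
I(X;Y,J)\le I(X;Y,J|U_\cl)\le H(Q)+H(J|U_\cl).
\]
Let $\sO$ be the subspace of open coordinates. Then $H(J|U_\cl)=\kappa\,\omega(\sO)$ and $\kappa\dim\sO=n\Lambda_1$. Also $H(Q)\le n(\Lambda_2+Md\kappa+O(\mu))$. For large $\mu$, we obtain $\omega(\sO)\ge\dim\sO-2Mnd$. By submodularity,
\begin{equation}\label{eq:r2}
\omega(\sV)\ge\dim\sV-2Mnd\qquad\text{for all }\sV\subseteq\sO .
\end{equation}

\emph{Step 2: the $-$ queries use up the budget.} Let $\sA$, $\sB_D$ and $\sA^+_G$ be the coordinate subspaces of $A^-$, $B_D$ and $A^+_G$. Put $\sS:=\sA+\sB_{T^-}+\sA_G^+$. Since $\sL^-\subseteq\sS$, submodularity gives
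\begin{equation}\label{eq:r3}
\omega(\sL)\ge\omega(\sL^-|\sB_{T^-})+\omega(\sL^+|\sS).
\end{equation}
Modulo $\sB_{T^-}$, the space $\sL^-$ is spanned by the coordinates of $\sA$ selected by $G^-$. Take $2^\mu$ copies of $G^-$, conditionally i.i.d.\ given $T$, and let $\sV\subseteq\sA$ be spanned by all the coordinates they select. By submodularity, \eqref{eq:r2} and Lemma~\ref{lem:spread}(i),
\[
2^\mu\,\E\,\omega(\sL^-|\sB_{T^-})\ge\E\,\omega(\sV|\sB_{T^-})\ge\E\dim\sV-3Mnd\ge2^\mu Mn(1-o(1)).
\]
Together with \eqref{eq:r1} and \eqref{eq:r3}, this gives $\E\,\omega(\sL^+|\sS)\le n(\Delta/\kappa+o(1))$.

\emph{Step 3: the selected $+$ cells add little.} The space $\sS$ is determined by $(T,G^+)$. Take $d$ copies of $V^+$, conditionally i.i.d.\ given $(T,G^+)$. Modulo $\sA_G^+$, the resulting copies of $\sL^+$ span a subspace of $\sB_{T^+}$. Its expected codimension is $o(nd)$, by Lemma~\ref{lem:spread}(ii). Therefore
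\[
\E\,\omega(\sB_{T^+}|\sS)\le d\,\E\,\omega(\sL^+|\sS)+o(nd)\le nd(\Delta/\kappa+o(1)).
\]
Removing $\sA_G^+$ from the conditioning adds at most $Mn=o(nd)$.

Define $h(D):=\omega(\sB_D|\sA)/d$. It satisfies \eqref{eq:rank} even without the slack $\xi n$, and \eqref{eq:r2} gives $h(\cC^+)\ge|\cC^+|-2Mn$. So $h$ is a $\xi$-rank. We have shown that $\E\,h(T^+|T^-)\le n(\Delta/\kappa+o(1))$.

By Markov's inequality and \eqref{eq:par}, $h(T^+|T^-)\le\xi n$ with probability at least $1/2$. So \eqref{eq:loss} holds with constant $W$. But \eqref{eq:r1} gives $H(z(T))\ge n(\Lambda_0-M\kappa-\Delta)$. These two bounds contradict \eqref{eq:par}. \qed

\section{Multiple Access Diamond}

In this section we prove Theorem~\ref{thm:diamond}.

\subsection{Problem Formulation}

The first relay's input consists of the stores. The second relay's input consists of the queries and one claimed \emph{check} in $\F$ for each of the $2M$ stores. If every claimed check equals $\langle\vec q,u\rangle$ for its store and query, the output $Y$ is the string of all open parts of the stores and queries. Otherwise, it is the all-zero string of the same length. The links have rates $\Lambda_1$ and $\Lambda_2+M\kappa$. Put
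\[
\sR:=\Lambda_1+\Lambda_2 .
\]

\subsection{Achievability}

Suppose the machine halts, and take a wiring of size $n$ that satisfies all its indices. The message is the string of open parts, and the stores and queries are matched. The checks at $(-,j)$ and $(+,\sigma j)$ are then equal.

The source sends the open parts of the stores to the first relay. It sends the open parts of the queries and one check per pair to the second relay. Both relays can form their inputs, and the output equals the message. Hence $C\ge\sR$.

\subsection{Converse}

Suppose that the machine does not halt and that $C>\sR-\Gamma$. Let $\hat K$ be the claimed checks and $K$ the true ones. By Fano's inequality, some code satisfies
\[
H(Y)\ge n(\sR-\Gamma-1),\qquad H(U)\le n\Lambda_1,\qquad H(Q,\hat K)\le n(\Lambda_2+M\kappa).
\]

\emph{Step 1: rate bounds.} The open parts, together with one bit per channel use, determine $Y$. So $H(U_\op,Q_\op)\ge n(\sR-\Delta)$, and hence
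\begin{equation}\label{eq:d1}
H(U_\op)\ge n(\Lambda_1-\Delta),\qquad H(Q_\op|U)\ge n(\Lambda_2-\Delta).
\end{equation}
In particular, Lemma~\ref{lem:spread} applies with $W=U$, and $I(U;Q,\hat K)\le n(M\kappa+\Delta)$.

At time $i$, a wrong check forces $Y_i=0$. By \eqref{eq:fano} and $\sR\ge2M\kappa$,
\[
H(K_i|\hat K_i)\le1+2M\kappa\,\Pb(Y_i=0)\le\sR-H(Y_i)+2 .
\]
Summing over $i$ gives $H(K|\hat K)\le n\Delta$. Since $T$ is part of $Q$, the chain rule gives
\begin{equation}\label{eq:d2}
n(M\kappa+2\Delta)\ge I(U;Q,K)\ge I(A^-;Q,K\,|\,B_{T^-},T)+I(U;Q,K\,|\,A^-,B_{T^-},T).
\end{equation}

We will use the following inequality twice. Let $X\in\F^D$, and let $L$ be a random matrix that may depend on $(X,W')$. Let $L_1,\ldots,L_s$ be copies of $L$, conditionally i.i.d.\ given $(X,W')$. Then
\begin{equation}\label{eq:sample}
s\,I(X;L,LX|W')\ge I\big(X;(L_i,L_iX)_{i\le s}\,|\,W'\big)\ge H(X|W')-\kappa\big(D-\E\,\mathrm{rank}(L_1,\ldots,L_s)\big),
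\end{equation}
where the rank is that of the stacked matrix. The first inequality holds by conditional independence. The second holds because the observations confine $X$ to an affine subspace of dimension $D-\mathrm{rank}$.

\emph{Step 2: the $-$ queries use up the budget.} Given $B_{T^-}$, the pair $(Q,K)$ determines $(G^-,A^-_G)$. Apply \eqref{eq:sample} with $X=A^-$, $W'=(B_{T^-},T)$ and $s=2^\mu$. By \eqref{eq:d1}, $H(X|W')$ is within $n\Delta+Mnd\kappa+H(T)=O(nd)$ of its maximum. By Lemma~\ref{lem:spread}(i), the first term on the right of \eqref{eq:d2} is at least $Mn\kappa(1-o(1))$. So the second term is at most $n(2\Delta+o(1))$.

\emph{Step 3: the selected $+$ cells add little.} Put $W':=(A^-,B_{T^-},T,G^+,A_G^+)$. The variable $G^+$ is part of $Q$, and $(A_G^+,B_{T^+})$ is a function of $(U,T,G^+)$. So the second term in \eqref{eq:d2} is at least $I(B_{T^+};Q,K|W')$.

Given $W'$, the pair $(Q,K)$ determines $V^+$ and its port-wise inner products with $B_{T^+}$. Apply \eqref{eq:sample} with $X=B_{T^+}$ and $s=d$. By Lemma~\ref{lem:spread}(ii), $H(B_{T^+}|W')\le nd(2\Delta+o(1))$. Since $H(G^+,A_G^+)=O(n\mu)$, we conclude that
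\begin{equation}\label{eq:d3}
H(B_{T^+}\,|\,A^-,B_{T^-},T)\le nd(2\Delta+o(1)).
\end{equation}

\emph{Step 4: a rank from information densities.} Here the stores and the addresses may be dependent. We therefore use the following random set function, which is determined by $U$:
\[
h(D):=\frac1{d\kappa}\log\frac1{P_{B_D|A^-}(B_D|A^-)} .
\]
It is monotone, and $h(\emptyset)=0$. For fixed $D,D',D''$,
\[
\E\,2^{d\kappa(h(D|D'\cup D'')-h(D|D'))}\le1,\qquad\E\,2^{d\kappa(h(D|D')-|D|)}\le1 .
\]
The number of cells is $O(n)$. By Markov's inequality and a union bound over all triples, \eqref{eq:rank} fails with probability at most $2^{O(n)-\xi nd\kappa}=o(1)$.

By \eqref{eq:d1}, the variable $|\cC^+|-h(\cC^+)$ has mean at most $n\Delta/(d\kappa)$. By the second moment bound displayed above, its negative part has mean at most $2/(d\kappa)$. So it exceeds $2Mn$ with probability $o(1)$. Thus $h$ is a $\xi$-rank with probability $1-o(1)$.

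The function $h$ uses the law of $U$, rather than its law given $T$. By the chain rule for relative entropy, this mismatch costs at most $I(U;T)$:
\[
d\kappa\,\E\,h(T^+|T^-)\le H(B_{T^+}|A^-,B_{T^-},T)+I(U;T).
\]
Since $I(U;T)=O(n)$, \eqref{eq:d3} gives $\E\,h(T^+|T^-)\le n(2\Delta/\kappa+o(1))$. By Markov's inequality and \eqref{eq:par}, $h(T^+|T^-)>\xi n$ with probability at most $1/8+o(1)$.

So \eqref{eq:loss} holds with $W=U$. But \eqref{eq:d1} gives $H(z(T)|U)\ge n(\Lambda_0-\Delta)$. These two bounds contradict \eqref{eq:par}. \qed

\section{Discussion and Conclusion}

For unicast over acyclic networks of independent channels, the topologies with a computable capacity are exactly those on which routing and superposition coding attain the cut-set bound. One broadcast channel is enough to lose computability. So is one multiple access channel with two transmitters neither of which lies on all paths to the other. On these topologies, the gap left by unified inner bounds such as~\cite{LC,LL} cannot be closed by any computable refinement.

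\subsection*{Future Directions}

Our alphabets are very large and grow with the Turing machine. The theorem therefore says nothing about binary or Gaussian networks, or about any other fixed alphabet. The two outputs of our broadcast component are dependent given its input. We do not know whether Theorem~\ref{thm:relay} has an analogue for conditionally independent outputs, as in Cover's problem~\cite{Cover}. Our gap is additive, which leaves open approximation within a constant factor. It would also be natural to classify networks with cycles or with several destinations.

\appendix

\section{Proof of Proposition~\ref{prop:puzzle}}\label{app:puzzle}

We use the following result. It combines the translation of tailored games into subgroup tests in~\cite{BCLV} with the undecidability theorem of~\cite{BCV}.

\begin{theorem}[\cite{BCLV,BCV}]
From a Turing machine one can compute a finite set $\mathcal S$, a finite subset $\mathcal W$ of the free group on $\mathcal S$, a family $\mathcal P$ of subsets of $\mathcal W$, and a rational $\lambda>0$, with the following properties. Call a point $x$ of an action \emph{good} if $\{w\in\mathcal W:wx=x\}\in\mathcal P$. If the machine halts, then some action on a nonempty finite set has only good points. Otherwise, in every action on a nonempty finite set, at least a fraction $\lambda$ of the points are not good.
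\end{theorem}

The cited papers use a distribution over finitely many such conditions. We have taken the conjunction of the conditions in its support, which preserves both properties. We may assume that $1\notin\mathcal W$ and $\mathcal P\neq\emptyset$. (If $\mathcal P$ is empty, use $\mathcal W=\{s,s^{-1}\}$ and $\mathcal P=\{\{s\}\}$ for a generator $s$.)

\emph{Types.} Create two childless types $\mathsf u$ and $\mathsf v$. For each $s\in\mathcal S\cup\{0\}$, create a type $\mathsf h_s$ whose only child is $\mathsf v$. All further types will be of the following kinds:
\begin{itemize}
\item a \emph{$\mathsf u$-pointer} or a \emph{$\mathsf v$-pointer}, whose only child is $\mathsf u$ or $\mathsf v$, respectively;
\item an \emph{$s$-edge}, whose children are $\mathsf u$ and $\mathsf h_s$.
\end{itemize}
Number the types so that children come before parents.

Given a wiring, put $\tau_s:=\sigma_{\mathsf v}\sigma_{\mathsf h_s}\sigma_{\mathsf u}^{-1}$ and $\rho_s:=\tau_0^{-1}\tau_s$. The permutations $\rho_s$ generate an action $w\mapsto\rho_w$ of the free group on $\Omega$. Every $s$-edge $o$ satisfies $\phi_{o,\mathsf v}=\tau_s\phi_{o,\mathsf u}$. For a $\mathsf u$-pointer $x$, write $\pi_x:=\phi_{x,\mathsf u}$.

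\emph{Connections.} To \emph{connect} $\mathsf u$-pointers $x$ and $y$ by $s$, create a new $s$-edge $o$, a new $0$-edge $o'$, and a new $\mathsf v$-pointer $o''$. For both values of $\alpha$, use the atoms $(k,\alpha,k',\alpha)$ with
\[
(k,k')\in\{(x,o),\ (o,o''),\ (o'',o'),\ (o',y)\}.
\]
Their common types are $\mathsf u,\mathsf v,\mathsf v,\mathsf u$, in this order. If they hold at $i$, then $\pi_y(i,\alpha)=\rho_s\pi_x(i,\alpha)$. Conversely, if $\pi_y=\rho_s\pi_x$, then the three new permutations can be chosen so that these atoms hold everywhere.

Create a $\mathsf u$-pointer $x_w$ for every suffix $w$ of a reduced word in $\mathcal W$, and for the empty word $1$. Whenever $sw$ is such a suffix, connect $x_w$ and $x_{sw}$ by $s$. Whenever $s^{-1}w$ is one, connect $x_{s^{-1}w}$ and $x_w$ by $s$. If all connection atoms hold at $i$, then $\pi_{x_w}(i,\alpha)=\rho_w\pi_{x_1}(i,\alpha)$ for all these $w$ and both $\alpha$.

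\emph{Clauses.} Create further $\mathsf u$-pointers $y_{w,\alpha,c}$ for $w\in\mathcal W$, $\alpha\in\{0,1\}$ and $c\in[3]$. Every clause contains all the connection atoms. In addition, for each $\alpha$, it chooses a set $P\in\mathcal P$ and contains the following atoms.
\begin{itemize}
\item For $w\in P$, it contains the atom $\pi_{x_w}(i,\alpha)=\pi_{x_1}(i,\alpha)$.
\item For $w\in\mathcal W\setminus P$, it chooses $c\in[3]$. With $y=y_{w,\alpha,c}$, it contains the atoms $\pi_y(i,0)=\pi_{x_1}(i,\alpha)$ and $\pi_y(i,1)=\pi_{x_w}(i,\alpha)$.
\end{itemize}
There is one clause for each way of making these choices.

\emph{Soundness.} Since $\pi_y$ is injective, the last two atoms imply that $\rho_w$ moves $\pi_{x_1}(i,\alpha)$. So if $i$ is satisfied, both points $\pi_{x_1}(i,\alpha)$ are good. Since $\pi_{x_1}$ is a permutation, a non-halting machine gives at least $\lambda n$ unsatisfied indices.

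\emph{Completeness.} Take two copies of an action with only good points, and identify their union with $\Omega$. Let $\sigma_{\mathsf u},\sigma_{\mathsf v},\sigma_{\mathsf h_0}$ be the identity, let $\sigma_{\mathsf h_s}$ be the action of $s$, and let $\pi_{x_w}=\rho_w$. All connection atoms can then be made to hold.

Fix $w$ and $\alpha$. For each $i$ such that $p=(i,\alpha)$ is moved by $\rho_w$, consider the pair $(p,\rho_wp)$. Each pair meets at most two others, so the pairs split into three classes of disjoint pairs. On class $c$, the prescription $\pi_y(i,0)=p$, $\pi_y(i,1)=\rho_wp$ is injective. Extend it to a permutation for $y=y_{w,\alpha,c}$. Every index is now satisfied. \qed

\section{Proof of Lemma~\ref{lem:lookup}}\label{app:lookup}

Write $x\lesssim y$ if $x\le y+c\,\xi n$, where $c$ is computable from the puzzle alone. Write $x\approx y$ if both $x\lesssim y$ and $y\lesssim x$. We choose $\xi$ at the end. Fix a $\xi$-rank $h$.

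\emph{Step 1: lists.} For $D\subseteq\cC^-$ with $|D|\le Mn$, fix a set $\cL=\cL(D)\subseteq\cC^+$ that maximizes $(1-\xi)|\cL|-h(\cL|D)$. By maximality,
\begin{equation}\label{eq:dense}
h(D'\,|\,D\cup\cL)\ge(1-\xi)|D'|\qquad\text{for all }D'\subseteq\cC^+\setminus\cL .
\end{equation}
Comparison with the empty set gives $h(\cL|D)\le(1-\xi)|\cL|$. Hence
\[
|\cC^+|-2Mn\le h(D)+h(\cL|D)+h(\cC^+\setminus\cL\,|\,D\cup\cL)\le Mn+|\cC^+|-\xi|\cL|+2\xi n .
\]
So $|\cL(D)|\le(3M+2)n/\xi$. This bound does not depend on $\ell$.

\emph{Step 2: derivations.} Regard a word as an array of fields, namely its labels and the fields of its $-$ records. The $+$ records are tuples of these fields. The \emph{weight} of a field is its length divided by $\ell$. A \emph{derivation} fills in fields using at most $4m+10$ steps of the following kinds.
\begin{itemize}
\item \emph{Write.} Name a set of fields and give their values.
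\item \emph{Copy.} Name an atom and a set of indices. At those indices, copy the field of the common type from the atom's first record to its second.
\item \emph{Look up.} Name a set of ports whose $-$ records are already filled in, and let $D$ be the cells these records select. Name a subset of $\cL(D)$, and enter each cell $(+,j,r)$ in it as $r^+(j)=r$.
\end{itemize}
The \emph{cost} of a derivation is the total weight of the values it writes.

By Step 1, naming all the sets takes at most $c'n$ bits, where $c'$ is computable from the puzzle and $\xi$. So there are at most $2^{x\ell+c'n}$ derivations of cost at most $x$. Put $\ell_0:=\lceil2c'/\xi\rceil$. For $\ell\ge\ell_0$, at most $2^{n(\Lambda_0-\xi\ell/2)}$ label strings have a derivation of cost at most $n\Lambda_0/\ell-\xi n$.

It therefore suffices to derive a contradiction from a word $t$ with $h(t^+|t^-)\le\xi n$ whose label string has no such derivation. Fix such a word. Any derivation with fewer than $4m+10$ steps can be completed by writing the missing labels. Consequently, for every such derivation,
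\begin{equation}\label{eq:inc}
\text{weight of the labels of $t$ that it finds}\ \lesssim\ \text{its cost}.
\end{equation}

\emph{Step 3: the lists cover.} For a set $E$ of ports, let $t^\pm_E$ be the selected cells at those ports. Define
\[
\psi(E):=\{j:\ (+,j,r^+(j))\in\cL(t^-_E)\}.
\]
One look-up turns the $-$ records on $E$ into the $+$ records on $\psi(E)$, at no cost.

For $E=\emptyset$, \eqref{eq:inc} gives $|\psi(\emptyset)|\lesssim0$. Then \eqref{eq:dense} and \eqref{eq:rank} give $h(t^+)\gtrsim Mn$. Since $h(t^+|t^-)\lesssim0$ and $h(t^-)\lesssim Mn$, we get
\[
h(t^+)\approx h(t^-)\approx h(t^+\cup t^-)\approx Mn .
\]
By \eqref{eq:rank}, it follows that $h(t^\pm_E)\approx|E|$ for every $E$.

Fix $E$, and put $D:=t^-_E$, $D_1:=t^+_{\psi(E)}$ and $D_2:=t^+\setminus D_1$. By \eqref{eq:dense} and \eqref{eq:rank}, $h(D_2|D\cup D_1)\gtrsim|D_2|$. Hence
\[
h(D\cup D_1)=h(D\cup t^+)-h(D_2|D\cup D_1)\lesssim Mn-|D_2|=|D_1|\approx h(D_1).
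\]
That is, $h(t^-_E\,|\,t^+_{\psi(E)})\lesssim0$. For any $s\le m+3$ sets of ports, \eqref{eq:rank} now gives
\begin{equation}\label{eq:cover}
\Big|\bigcup_{i\le s}E_i\Big|\approx h\Big(\bigcup_{i\le s}t^-_{E_i}\Big)\lesssim h\Big(\bigcup_{i\le s}t^+_{\psi(E_i)}\Big)\approx\Big|\bigcup_{i\le s}\psi(E_i)\Big| .
\end{equation}

\emph{Step 4: the lists respect types.} Let $\Omega_k$ be the set of ports of type $k$. Take $E_1,E_2,E_3\subseteq\Omega_k$, with union $E$. Let $x$ be the number of ports of type $k$ in $\bigcup_i\psi(E_i)$, and let $y$ be the number of ports of larger type in it. We prove by induction on $k$ that
\begin{equation}\label{eq:types}
x\approx|E|\qquad\text{and}\qquad y\lesssim0 .
\end{equation}
Apply \eqref{eq:cover} to $\Omega_1,\ldots,\Omega_{k-1},E_1,E_2,E_3$. By induction, the sets $\psi(\Omega_l)$ with $l<k$ contain $\lesssim0$ ports of type at least $k$. So $2n(k-1)+|E|\lesssim2n(k-1)+x+y$, that is, $|E|\lesssim x+y$.

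Now consider the following derivation. Write the $-$ records on $E$, at cost $\delta_k|E|$, and look up $E_1,E_2,E_3$. Write the remaining $+$ records of type $k$, at cost $\delta_k(2n-x)$. This reveals all $-$ records of the children of $k$. Go down through the proper descendants $l$ of $k$. For each, look up $\Omega_l$ and write the missing $+$ records of type $l$. By induction, these last steps cost $\lesssim0$.

This derivation finds all labels of the types $l\preceq k$, which have total weight $2n\delta_k$. It also finds $y$ labels of larger types, each of weight at least $\delta_k+1$. So \eqref{eq:inc} gives
\[
\delta_k(x+y)+y\lesssim\delta_k|E| .
\]
Together with $|E|\lesssim x+y$, this proves \eqref{eq:types}.

\emph{Step 5: the lists define permutations.} Fix $k$, identify $\Omega_k$ with $\Omega$, and put $\psi_k(E):=\psi(E)\cap\Omega_k$ for $E\subseteq\Omega$. We claim that some permutation $\sigma_k$ of $\Omega$ satisfies
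\begin{equation}\label{eq:perm}
|\psi_k(E)\,\triangle\,\sigma_k(E)|\lesssim0\qquad\text{for all }E\subseteq\Omega .
\end{equation}
By inclusion--exclusion, the size of a symmetric difference of three sets is a fixed linear combination of the sizes of their unions. So \eqref{eq:types} implies, for all $E,E'$,
\[
|\psi_k(E)\,\triangle\,\psi_k(E')\,\triangle\,\psi_k(E\triangle E')|\lesssim0 .
\]
We use the linearity test~\cite{BLR,BCHKS}. It states that if $f:\F_2^\Omega\to\F_2$ has $f(x)+f(y)\ne f(x+y)$ with probability $\epsilon$ for uniform $x,y$, then $f$ differs from some linear function on at most a fraction $\epsilon$ of the inputs.

Apply it to $E\mapsto\mathbf 1\{p\in\psi_k(E)\}$ for each $p\in\Omega$. We obtain sets $I_p\subseteq\Omega$ such that the map
\[
\chi(E):=\{p:\ |I_p\cap E|\text{ is odd}\}
\]
satisfies $\E|\psi_k(E')\triangle\chi(E')|\lesssim0$ for uniform $E'$. Now fix any $E$. Both $E'$ and $E\triangle E'$ are uniform, and $\chi$ is linear. By the triangle inequality, $|\psi_k(E)\triangle\chi(E)|\lesssim0$. In particular, $|\chi(E)|\approx|E|$ for every $E$. We apply this to three choices of $E$.
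\begin{itemize}
\item Taking $E=\Omega$ shows that $|I_p|$ is even for $\lesssim0$ points $p$.
\item Let $E$ contain each point independently with probability $1/4$. Then $\Pb(p\in\chi(E))=(1-2^{-|I_p|})/2$. This equals $1/4$ if $|I_p|=1$, and is at least $7/16$ if $|I_p|\ge3$. So all but $\lesssim0$ of the sets $I_p$ are singletons.
\item Let $E$ be the union of these singletons. Then $|E|\approx|\chi(E)|\approx2n$.
\end{itemize}
For each $p'$ in this last set $E$, choose a point $\sigma_k(p')$ with $I_{\sigma_k(p')}=\{p'\}$. This map is injective, and any extension of it to a permutation satisfies \eqref{eq:perm}.

\emph{Step 6: the permutations solve the puzzle.} By hypothesis, the wiring $(\sigma_k)$ leaves at least $\lambda n$ indices unsatisfied. Each symbol of $t$ obeys some clause. So there is an atom $(k,\alpha,k',\alpha')$, with common type $l$, and a set of at least $\lambda n/(4m^2)$ indices $i$ with two properties. The records $r^-(k,(i,\alpha))$ and $r^-(k',(i,\alpha'))$ agree in field $l$, but
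\[
\phi_{k,l}(i,\alpha)\ne\phi_{k',l}(i,\alpha').
\]
Each of these pairs of points meets at most two others. Choose a set $I$ of at least $\lambda n/(12m^2)$ such indices whose pairs are disjoint.

Consider the following derivation. Write the $-$ records of type $k$ on $I\times\{\alpha\}$. Copy field $l$, and write the other fields of the $-$ records of type $k'$ on $I\times\{\alpha'\}$. So far the cost is $(\delta_k+\delta_{k'}-\gamma_l)|I|$.

Now go down through the descendants of $k$ and of $k'$. Whenever the $-$ records of a type $l'$ are known on a set $E$, one look-up and one write give the $+$ records on $\sigma_{l'}(E)$. By \eqref{eq:perm}, this costs $\lesssim0$.

For each $l'\preceq k$, the derivation finds the labels of type $l'$ on $\phi_{k,l'}(I\times\{\alpha\})$, and likewise for $k'$. The only type common to both is $l$, and there the two sets of positions are disjoint. So the labels found have total weight $(\delta_k+\delta_{k'})|I|$.

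By \eqref{eq:inc}, $\gamma_l|I|\lesssim0$. Thus $\lambda\le c\,\xi$ for a constant $c$ computable from the puzzle. Choosing $\xi<\min\{1,\lambda/c\}$ gives the contradiction. \qed

\end{document}
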